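# Perfect screening and fractional statistics for the two-dimensional Coulomb gas at any temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two-dimensional Coulomb gas screens point charges at every inverse temperature $\beta>0$, with no assumption on its phase. The free energy of finitely many positive guest charges in the bulk is constant up to a bounded error, at all separations from the microscale to the macroscale. In every thermodynamic limit, it converges to a constant as the charges are pulled apart. This is the screening hypothesis on which the theory of Laughlin's quasi-holes rests. For every filling fraction $1/m$, we prove that a quasi-hole carries a sharp charge $1/m$. We also prove that exchanging two quasi-holes along any large polygonal path, or a generic smooth one, produces the statistical Berry phase $\pi/m$ predicted by Arovas, Schrieffer and Wilczek.

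**Keywords:** Coulomb gas, one-component plasma, screening, Laughlin state, anyons, Berry phase.

## 1. Introduction

### 1.1. Setting of the problem

We consider the Coulomb gas in $\mathbb R^2=\mathbb C$ at inverse temperature $\beta>0$, with Gibbs measure
$$d\mathbb P_N(X)=\frac1{Z_N}e^{-\beta H_N(X)}dX,\qquad H_N(X)=-\sum_{i<j}\log|x_i-x_j|+\frac12\sum_{i=1}^N|x_i|^2. \tag{1.1}$$
In these units the interparticle distance is of order one, and the equilibrium measure is $\mu=\frac1\pi\mathbf 1_{B(0,\sqrt N)}$. We write
$$\mathrm{fl}=\sum_{i=1}^N\delta_{x_i}-\mu,\qquad \mathrm{Fluct}(f)=\int f\,d\mathrm{fl}.$$

Let us insert *guest charges* $q_1,\dots,q_n>0$, of sum $Q$, at distinct points $w=(w_1,\dots,w_n)$ of the droplet. They interact with the gas, with each other and with the confining potential. Up to a factor independent of $w$, the partition function of the enlarged system is
$$\mathcal Z_N(w)=N^{-\beta Q^2/4}\prod_{a<b}|w_a-w_b|^{\beta q_aq_b}\;\mathbb E_N\big[e^{\beta\,\mathrm{Fluct}(u)}\big],\qquad u=\sum_aq_a\log|\cdot-w_a|. \tag{1.2}$$
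The *screening hypothesis* states that the gas surrounds each guest by a cloud of exactly opposite charge, so that $\mathcal Z_N(w)$ no longer depends on $w$ when the guests are far apart.

Its best-known use is in the fractional quantum Hall effect. Laughlin's state [La] at filling $1/m$, with quasi-holes at $w$, is
$$\Psi_w(X)=\prod_{a,i}(x_i-w_a)\prod_{i<j}(x_i-x_j)^m\,e^{-\frac m2\sum_i|x_i|^2}.$$
With $\beta=2m$ and $q_a=1/m$, one has
$$\|\Psi_w\|^2=c_N\,\mathcal Z_N(w)\,e^{\sum_a|w_a|^2}\prod_{a<b}|w_a-w_b|^{-2/m}. \tag{1.3}$$
Since $\Psi_w$ is holomorphic in $w$, its Berry connection $\mathcal A_N=-\mathrm{Im}\langle\Psi_w,d\Psi_w\rangle/\|\Psi_w\|^2$ equals
$$\mathcal A_N=-\sum_a\mathrm{Im}(\bar w_a\,dw_a)+\frac1m\sum_{a<b}d\arg(w_a-w_b)-\mathrm{Im}\,\partial\log\mathcal Z_N, \tag{1.4}$$
where $\partial=\sum_a dw_a\,\partial_{w_a}$. The first term is the Aharonov–Bohm term. The second one says that quasi-holes are anyons, as predicted in [Ha, ASW]. The prediction amounts to discarding the third term. This is usually justified by assuming that the plasma is a fluid with rapidly decaying correlations, see for instance [Re]. To our knowledge that assumption is unproved for every $m\ge2$, and simulations suggest that it fails for large $m$ [CLWH].

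We prove the screening hypothesis and the fractional statistics without it.

### 1.2. Comparison with the literature

Smooth linear statistics of (1.1) are asymptotically Gaussian for every $\beta$ [LS, BBNY]. Serfaty [Se], using the local laws of [AS1], proved this down to the microscale and with a rate. If $\mathrm{Fluct}(u)$ behaved in the same way, the expectation in (1.2) would cancel the prefactor. But $u$ is singular, and the microscopic neighborhoods of the guests make a non-Gaussian contribution of order one.

At $\beta=2$, asymptotics of (1.2) are Fisher–Hartwig formulas for the Ginibre ensemble [WW, BDHK]. The corresponding case $m=1$ of the quasi-hole problem is treated in [LLR], following the proposal of [LR]. For general $\beta$, exponential moments of regularized logarithms are computed in [LLZ, Pe]. It is pointed out in [LLZ] that the quasi-hole problem needs more precision than is reached there.

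A fluid phase at high temperature was recently established in [BL]. Laughlin states on thin cylinders are analyzed in [JLS], and abelian anyons are derived for lattice models under a spectral gap assumption in [BBDF].

We use two methods from earlier work. One is the transport method of [LS, Se], together with the bound of [Se] on its "anisotropy" term. The other is the Mermin–Wagner argument by localized translations [FP]. Leblé [Le1, Le2] adapted it to this model and proved that the infinite-volume limits are translation invariant. We need a version conditioned on the tail $\sigma$-field, and we prove it below.

## 2. Main results

### 2.1. Assumptions and further definitions

We fix $\beta>0$, the charges $q_a>0$, and $\lambda\in(0,1)$. Constants may depend on these parameters, but not on $N$ or $w$. We always assume that $N$ is large and that $|w_a|\le\lambda\sqrt N$. We set
$$\mathrm{sep}(w)=\min_{a\ne b}|w_a-w_b|,\qquad \alpha=\min(1,\beta q_1,\dots,\beta q_n).$$
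The law of the gas in the presence of the guests is $\mathbb P_N^w\propto e^{\beta\,\mathrm{Fluct}(u)}\mathbb P_N$.

Let $\eta$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Charges will be measured with the slowly varying cutoff
$$\varphi_K(x)=\frac1K\sum_{k=K+1}^{2K}\eta(2^{-k}x).$$

### 2.2. Bounds on the free energy and on the screening charge

**Theorem 1** (Screening at finite $N$). *We have*
$$C^{-1}\le\frac{\mathcal Z_N(w)}{\prod_{a<b}\min(1,|w_a-w_b|)^{\beta q_aq_b}}\le C. \tag{2.1}$$
*Moreover, if $K\ge C$ and $8^K\le\min(\mathrm{sep}(w),\sqrt N)$, then for each $a$,*
$$\mathbb E_N^w\Big[\big(\mathrm{Fluct}(\varphi_K(\cdot-w_a))+q_a\big)^2\Big]\le\frac CK. \tag{2.2}$$

Thus exactly $q_a$ particles are missing around $w_a$, with vanishing variance. For a Laughlin quasi-hole this number is $1/m$.

### 2.3. Perfect screening

**Theorem 2** (The screening hypothesis at any temperature). *Every subsequence of $(\mathcal Z_N)$ has a further subsequence which converges at every $w$. Any such limit $\mathcal Z$ is invariant under translations and rotations, and there is $\mathcal Z_\infty\in(0,\infty)$ such that*
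$$\mathcal Z(w)\to\mathcal Z_\infty\qquad\text{as }\mathrm{sep}(w)\to\infty. \tag{2.3}$$
*If $n=2$, there is $s\in L^1(0,\infty)$ such that, as a function of $r=|w_1-w_2|\ge1$,*
$$\mathcal Z(r)=\mathcal Z_\infty+\int_0^\infty J_0(kr)s(k)\,dk+O(r^{-\alpha}), \tag{2.4}$$
*where $J_0$ is the Bessel function.*

A first application is the algebraic off-diagonal order predicted by Girvin and MacDonald [GM]. Let $\Psi$ be the normalized Laughlin state without quasi-holes, and let
$$\tilde\rho_N(x,y)=N\int|\Psi(x,X')|\,|\Psi(y,X')|\,dX'.$$

**Corollary 2.1.** *For every $m$, $\tilde\rho_N(x,y)$ is bounded above and below by constant multiples of $(1+|x-y|)^{-m/2}$ for $x,y\in B(0,\lambda\sqrt N)$. Every pointwise subsequential limit satisfies $\tilde\rho(x,y)\sim c|x-y|^{-m/2}$ as $|x-y|\to\infty$, for some $c>0$.*

### 2.4. Fractional statistics

Let $\beta=2m$ and $q_a=1/m$. A *braid* $\gamma$ is a piecewise smooth path of $n$ distinct points whose final position is a permutation of the initial one. Its *statistical phase* is its Berry phase with the Aharonov–Bohm term removed:
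$$\Theta_N(\gamma)=\int_\gamma\Big(\mathcal A_N+\sum_a\mathrm{Im}(\bar w_a\,dw_a)\Big).$$

For $n=2$, we call $\gamma$ *admissible* if on each closed smooth piece either $w_1-w_2$ is constant, or $|w_1-w_2|$ has only nondegenerate critical points. Every piecewise linear braid is admissible, and so is an open dense set of smooth braids.

**Theorem 3** (Laughlin quasi-holes are anyons). *Let $m\ge1$ be an integer. In (1) and (2), let $N\to\infty$ along any subsequence on which $\mathcal Z_N$ converges.*

1. *If $n=2$ and $\gamma$ is an admissible braid along which $\arg(w_1-w_2)$ increases by $k\pi$, then*
$$\lim_{R\to\infty}\ \lim_{N\to\infty}\Theta_N(R\gamma)=\frac{k\pi}m. \tag{2.5}$$
2. *For any $n$, the pull-back of $\mathcal A_N+\sum_a\mathrm{Im}(\bar w_a\,dw_a)$ by $w\mapsto Rw$ converges, in the same order of limits, to $\frac1m\sum_{a<b}d\arg(w_a-w_b)$. The convergence is in the sense of distributions away from the diagonals.*
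3. *Let $\Lambda\ge2$ and $1\le|x|\le\lambda\sqrt N/\Lambda$. Let $z(t)$ go from $1$ to $i\Lambda$ and then to $-1$ along two logarithmic spirals, each turning by $\pi/2$. The exchange $\gamma=(zx,-zx)$ satisfies $|\Theta_N(\gamma)-\pi/m|\le C/\log\Lambda$, uniformly in $N$.*

Let us state what is not proved. We have no rate in (2.3) or (2.5), where $N\to\infty$ is taken first, and we do not show that $\mathcal Z$ is unique. Theorem 1 and Theorem 3(3), on the other hand, hold up to macroscopic separations. We also do not treat rotations at constant distance $|w_1-w_2|$. Heuristically, in a solid phase $\mathcal Z(r)$ has a slowly decaying oscillating tail, so we do not expect (2.5) to hold for such paths for all $m$.

### 2.5. Outline of the proof

We push the gas away from the guests by a map $T$ which removes exactly the screening charge from the background. Its displacement decays like the inverse of the distance to the guests. Each dyadic scale could then change the energy by an amount of order one, but the anisotropy bound of [Se] makes these contributions summable. Hence $\mathbb P_N^w$ is the image under $T$ of a measure whose density with respect to $\mathbb P_N$ is bounded in $L^2$. This gives Theorem 1.

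The main observation is that the slowly decaying part of this energy is *linear* in the displacement, and so it is additive over the guests. The density therefore factorizes into one random field per guest, with an error $\mathrm{sep}(w)^{-\alpha}$. For quasi-holes $\alpha=1$, which is much better than the rate in the anisotropy bound.

In the limit $N\to\infty$ these fields are stationary. The Mermin–Wagner argument shows that tail events are translation invariant. It follows that, given the tail, the fields are mixing and have absolutely continuous spectrum. This gives Theorem 2.

Finally, $J_0$ decays like $r^{-1/2}$, while a nondegenerate turning point of a braid of size $R$ amplifies oscillations by $R^{1/2}$. The two effects balance exactly, and absolute continuity supplies the remaining $o(1)$.

### 2.6. Plan of the paper

Section 3 recalls the estimates that we use and derives a multiscale bound on quadratic statistics. Section 4 constructs the transport and estimates its energy. Sections 5, 6 and 7 prove Theorems 1, 2 and 3 respectively.

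## 3. Preliminaries

### 3.1. Energy and known estimates

The *bulk* is the disc $B(0,\frac{1+\lambda}2\sq N)$. For $p=1,2$ we use the Orlicz norms $\|Y\|_{(p)}=\inf\{t>0:\mathbb E_Ne^{|Y/t|^p}\le2\}$. They control all moments and satisfy $\|YY'\|_{(1)}\le\|Y\|_{(2)}\|Y'\|_{(2)}$.

Vector fields are viewed as complex functions. We set
$$\mathcal Q[K]=\iint_{x\ne y}K\,d\mathrm{fl}\,d\mathrm{fl},\qquad[\psi](x,y)=\frac{\psi(x)-\psi(y)}{x-y},\qquad\mathsf A[\psi]=\tfrac12\mathcal Q\big[\mathrm{Re}[\psi]\big].$$
Up to sign, $\mathsf A$ is the anisotropy of [LS, Se].

For a measure $\mu'$ of mass $N$, let
$$\mathsf F(X,\mu')=-\frac12\iint_{x\ne y}\log|x-y|\,d\Big(\sum_i\delta_{x_i}-\mu'\Big)^{\otimes2}.$$
Expanding the square gives $H_N=\mathsf F(X,\mu)+\sum_i\zeta(x_i)+\text{const}$, where $\zeta$ vanishes on the droplet. If $T=\mathrm{Id}+\psi$ is a diffeomorphism and $\psi$ is supported in the bulk, then
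$$\mathsf F(TX,T\#\mu)=\mathsf F(X,\mu)-\tfrac12\mathcal Q\big[\log|1+[\psi]|\big]. \tag{3.1}$$

A *bump at scale $\ell\ge1$* is a smooth function $f$, supported in a disc of radius $\ell$ inside the bulk, with $|D^kf|\le\ell^{-k}$ for $0\le k\le4$.

**Proposition 3.1** ([Se]). *If $f$ and $\psi$ are bumps at scale $\ell$, then*
$$\|\mathrm{Fluct}(f)\|_{(2)}\le C,\qquad\|\mathsf A[\psi]\|_{(1)}\le C\ell^{4/5}.$$

*Proof.* We only need to translate the statements of [Se] into our units. We may assume that $\ell$ exceeds a large constant, that $\ell/\sqrt N$ is small, and that $f$ is real. Theorem 1 and Proposition 3.7(3) of [Se] give
$$\log\mathbb E_Ne^{\tau\mathrm{Fluct}(f)}\le C(|\tau|+\tau^2)\quad(|\tau|\le c\ell^2),\qquad\log\mathbb E_Ne^{c\,\mathrm{Fluct}(f)^2}\le C\ell^2.$$
These yield Gaussian tails below and above the level $\ell^2$, respectively.

Lemma 7.2 of [Se], with the rate from Proposition 6.4 there (evaluated in its Section 7.3), gives
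$$\log\mathbb E_Ne^{\tau\mathsf A[\psi]/\ell}\le C|\tau|\,\ell^{-1/4}(\log\ell)^{3/4}\qquad\big(|\tau|\le c\ell^{7/4}(\log\ell)^{-1/4}\big).$$
We take $\tau=\pm\ell^{1/5}$.

In [Se] these bounds are centered at the thermal equilibrium measure $\mu_\theta$, and the last one contains a deterministic shift proportional to $\int\mathrm{div}(\psi\mu_\theta)\log\mu_\theta$. For the quadratic potential, $\mu_\theta-\mu$ is smaller than any power of $N^{-1}$ in $C^1$ of the bulk ([AS2], [Se, Section 2.1]). By the Euler–Lagrange equations, so is the electric field that it generates there. Both modifications are therefore deterministic and negligible. ∎

We also use that, for every $f\in C_c^4(\mathbb C)$ and every $\tau\in\mathbb R$, the quantity $\mathbb E_Ne^{\tau\mathrm{Fluct}(f(\cdot/\sqrt N))}$ converges as $N\to\infty$. This is the form in which [LS, Theorem 1] is proved. The support of $f$ may meet the edge of the droplet.

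Let $\mathcal X$ be the Banach space of continuous functions with finite norm $\|f\|_{C^4(\bar B(0,2))}+\sup_x|f(x)|/(1+|x|)$.

**Lemma 3.2.** *The function $f\mapsto\sup_N\log\mathbb E_Ne^{|\mathrm{Fluct}(f(\cdot/\sqrt N))|}$ is finite and continuous on $\mathcal X$. In particular, $\|\mathrm{Fluct}(f(\cdot/\sqrt N))\|_{(1)}\le C\|f\|_{\mathcal X}$.*

*Proof.* The part $\eta f$ is covered by [LS]. Taking $0\le\eta\le1$ here, the fluctuation of $(1-\eta)f$ is bounded by $C\|f\|_{\mathcal X}$ times that of $|x|^2-\eta|x|^2$.

By homogeneity, $\frac\beta2\sum|x_i|^2$ has a Gamma law with parameter $N+\beta N(N-1)/4$. So each exponential moment of $\mathrm{Fluct}(|x|^2/N)$ is bounded for $N$ large. For the finitely many remaining $N$ we use the linear growth of $f$.

The function in the statement is thus finite. It is convex and lower semicontinuous on a Banach space, hence continuous. ∎

Finally, the correlation functions of $\mathbb P_N$ satisfy, in $B(0,\lambda\sqrt N+C)$,
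$$\rho_1\le C,\qquad\rho_2\le C. \tag{3.2}$$
This is known (see [Th]) and quickly checked. The density of $\mathbb P_N$, multiplied by $e^{\beta|x_i-z|^2/2}$, is subharmonic in $x_i$. The mean value inequality thus bounds $\rho_k(z_1,\dots,z_k)$ by $C\,\mathbb E_N\prod_j\#(X\cap B(z_j,1))$, and Proposition 3.1 applies.

### 3.2. Multiscale control of linear and quadratic statistics

Let $\rho=(1-\lambda)\sqrt N/20$, let $100\le r_0\le\rho/2$, and set
$$d_a(x)=r_0+|x-w_a|,\qquad d=\min_ad_a.$$
Until $r_0$ is fixed in Section 4.2, constants do not depend on it.

Cover $\{d\le4\rho\}$ by discs $B$ with bounded overlap, where the radius $\ell_B$ is $1/100$ of the value of $d$ at the center. There are at most $C$ discs in each dyadic range of radii. Take smooth cutoffs $\chi_B$ supported in $B$, with $|D^k\chi_B|\le C_k\ell_B^{-k}$, such that $\chi_\infty=1-\sum_B\chi_B$ vanishes on $\{d\le4\rho\}$. Write $B\sim B'$ if $\mathrm{dist}(B,B')\le\max(\ell_B,\ell_{B'})$. Each disc has boundedly many such neighbors, and their radii are comparable to its own.

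Let $S$ be the space of smooth functions supported in $\{d\le2\rho\}$, with the norm
$$|\psi|_S=\max_{k\le25}\ \sup_x\ d(x)^{k+1}|D^k\psi(x)|.$$
Each $\chi_B\psi$ is $C|\psi|_S/\ell_B$ times a bump. Hence, if $\psi$ vanishes on $\{d<L\}$ for some $L\ge r_0$, Proposition 3.1 gives
$$\|\mathrm{Fluct}(\psi)\|_{(1)}+\|\mathsf A[\psi]\|_{(1)}\le CL^{-1/5}|\psi|_S. \tag{3.3}$$
Only four derivatives of $\psi$ are used here. For $L=r_0$ the vanishing condition is empty.

We say that a symmetric kernel $K$ *has weight* $\mathsf m(x,y)$ if it vanishes when $d(x)$ and $d(y)$ both exceed $2\rho$, and if, for $x\ne y$ and $j,k\le10$,
$$|D_x^jD_y^kK|\le\mathsf m(x,y)\,\big(d(x)\wedge|x-y|\big)^{-j}\big(d(y)\wedge|x-y|\big)^{-k}.$$
Up to constants, weights multiply under products. For $\psi\in S$,
$$[\psi]\ \text{ has weight }\ \frac{C|\psi|_S}{d(x)d(y)}. \tag{3.4}$$
Indeed, if $|x-y|\ge d(x)/2$ then $|x-y|\ge d(y)/3$, and we differentiate the quotient directly. Otherwise we use
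$$[\psi](x,y)=\int_0^1\Big(\partial\psi+\frac{\bar x-\bar y}{x-y}\,\bar\partial\psi\Big)(y+t(x-y))\,dt.$$

**Lemma 3.3.** *Let $K$ have weight $\mathsf m$. Let $\mathsf m_{BB'}$ and $\mathsf m_{B\infty}$ be the suprema of $\mathsf m$ over the parts of $\mathrm{supp}\,K$ lying in $B\times B'$ and in $B\times\{d\ge4\rho\}$. Then*
$$\|\mathcal Q[K]\|_{(1)}\le C\sum_{B\sim B'}\ell_B^2\,\mathsf m_{BB'}+C\sum_{B\not\sim B'}\mathsf m_{BB'}+C\sqrt N\sum_B\mathsf m_{B\infty}.$$
*The same bound holds for $\mathbb E_N|\mathcal Q[K]|$ without the factor $\sqrt N$.*

*Proof.* First consider a kernel $K'$ which vanishes near the diagonal and is supported in a product of bulk discs of radii $\ell$ and $\ell'$. Suppose that $|D_x^jD_y^kK'|\le\ell^{-j}\ell'^{-k}$ for $j,k\le10$. Expanding in Fourier series and multiplying by cutoffs, we write $K'=\sum_pc_pf_p(x)g_p(y)$, where $f_p,g_p$ are bumps and $\sum|c_p|\le C$. Proposition 3.1 gives $\|\mathcal Q[K']\|_{(1)}\le C$. This handles $K\chi_B(x)\chi_{B'}(y)$ when $B\not\sim B'$.

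If $B\sim B'$, we decompose smoothly according to $|x-y|\simeq2^j$, for $1\le2^j\le C\ell_B$. The $j$-th part is a sum of $O(\ell_B^24^{-j})$ kernels of the preceding type at scale $2^j$, each multiplied by $C\mathsf m_{BB'}$. The remaining part, where $|x-y|\le2$, is bounded by $\mathsf m_{BB'}\sum_D|\mathrm{fl}|(D)^2$, where $D$ runs over $O(\ell_B^2)$ discs of radius $4$. Each $|\mathrm{fl}|(D)$ has bounded $\|\cdot\|_{(2)}$ norm, by Proposition 3.1.

On the support of $K\chi_B(x)\chi_\infty(y)$ we have $|x-y|\ge2\rho$, and we expand in $x$ only. This gives $C\mathsf m_{B\infty}\sum_pc_pf_p(x)g_p(y/\sqrt N)$, with $f_p$ and $c_p$ as before and $g_p$ bounded in $C^4(\mathbb C)$. By Lemma 3.2 the fluctuation of $g_p(\cdot/\sqrt N)$ has bounded $\|\cdot\|_{(1)}$ norm, hence bounded $L^2$ norm. It is also at most $CN$, so its $\|\cdot\|_{(2)}$ norm is at most $C\sqrt N$. Both claims follow. ∎

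## 4. Comparison of energies through transport

### 4.1. Stability and almost additivity

By (3.1), the random part of the cost of the change of variables $\mathrm{Id}+\psi$ is
$$\mathcal E[\psi]=\frac\beta2\mathcal Q\big[\log|1+[\psi]|\big]+\mathrm{Fluct}\big(\log\det(I+D\psi)\big).$$
In this subsection $M$ is given, constants may depend on $M$, and $r_0$ is large in terms of $M$. Thus $[\psi]$ and $D\psi$ are uniformly small when $|\psi|_S\le nM$.

**Lemma 4.1.** *If $|\psi|_S,|\psi'|_S\le nM$ and $\psi=\psi'$ on $\{d<L\}$, where $L\ge r_0$, then*
$$\|\mathcal E[\psi]-\mathcal E[\psi']\|_{(1)}\le CL^{-1/5}|\psi-\psi'|_S.$$

*Proof.* We may assume that $L\le2\rho$. Write $\log|1+z|=\mathrm{Re}\,z+\mathrm{Re}\,\mathsf r(z)$, where $\mathsf r$ is analytic and vanishes to second order at $0$. The linear part contributes $\beta\mathsf A[\psi-\psi']$. This term and the Jacobian term are controlled by (3.3).

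By (3.4), the kernel $\mathsf r([\psi])-\mathsf r([\psi'])$ has weight $C|\psi-\psi'|_S\,d(x)^{-2}d(y)^{-2}$. It vanishes when $d(x),d(y)<L$. Lemma 3.3 bounds its contribution by $C|\psi-\psi'|_S(L^{-2}+\rho^{-1})$. ∎

**Lemma 4.2.** *Let $\psi_1,\dots,\psi_n\in S$ satisfy $|D^k\psi_a|\le Md_a^{-k-1}$ for $k\le25$. If $R=\mathrm{sep}(w)\ge r_0$, then*
$$\Big\|\mathcal E\Big[\sum_a\psi_a\Big]-\sum_a\mathcal E[\psi_a]\Big\|_{(1)}\le\frac CR.$$

*Proof.* The function $\log(1+\sum z_a)-\sum\log(1+z_a)$ vanishes on the coordinate axes. It therefore equals $\sum_{a<b}z_az_bh_{ab}(z)$, with $h_{ab}$ analytic near $0$. For $a\ne b$,
$$\frac1{d_ad_b}\le Cg,\qquad g=\frac1{d\max(d,R)}.$$
We apply (3.4) to each $\psi_a$, with $d_a$ in place of $d$. The kernel that we must estimate then has weight $Cg(x)g(y)$. The three sums in Lemma 3.3 are at most $CR^{-2}\log R$, $CR^{-2}$ and $CR^{-1}N^{-1/2}$.

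In the same way, the difference of the logarithms of the Jacobians has $k$-th derivatives bounded by $Cg^2d^{-k}$ for $k\le4$. It is controlled by (3.3). ∎

### 4.2. Choice of transport

Let $\omega$ be a smooth radial probability density supported in $\{\frac12\le|x|\le1\}$. Set $\omega_\ell=\ell^{-2}\omega(\cdot/\ell)$ and $\mathsf l_\ell=\log|\cdot|*\omega_\ell$. Then $\mathsf l_\ell\ge\log|\cdot|$, with equality outside $B(0,\ell)$, and $\mathsf l_\ell$ is constant in $B(0,\ell/2)$.

We split $u=\mathsf f+\xi+U$, where
$$\mathsf f=\sum_aq_a(\log|\cdot|-\mathsf l_{r_0})(\cdot-w_a),\qquad\xi=\sum_aq_a(\mathsf l_{r_0}-\mathsf l_\rho)(\cdot-w_a),\qquad U=\sum_aq_a\mathsf l_\rho(\cdot-w_a).$$
Note that $\mathsf f\le0$. We have $\Delta\xi=2\pi\nu$, where
$$\nu=\nu_0-\nu_1,\qquad\nu_0=\sum_aq_a\omega_{r_0}(\cdot-w_a),\qquad\nu_1=\sum_aq_a\omega_\rho(\cdot-w_a).$$
For $r_0$ large, $|\nu|\le1/(2\pi)$. Let $T=\mathrm{Id}+\psi$ be the time-one map of the flow of
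$$v_t=\frac{\nabla\xi}{2\pi(\frac1\pi-t\nu)},\qquad0\le t\le1.$$
The continuity equation gives
$$T\#\mu=\mu-\nu. \tag{4.1}$$
We denote by $\mathsf f_a$, $v_{a,t}$ and $T_a=\mathrm{Id}+\psi_a$ the same objects for the single guest $(q_a,w_a)$.

**Lemma 4.3.** *There is $M$, depending only on the charges, such that for $r_0$ large we have $|\psi|_S\le M$ and $|D^k\psi_a|\le Md_a^{-k-1}$ for $k\le25$. Moreover,*
$$\Big|\psi-\sum_a\psi_a\Big|_S\le\frac C{\mathrm{sep}(w)}.$$

*Proof.* Fix $x$ and work in $B(x,d(x)/2)$, in coordinates rescaled by $d(x)$. Let $\epsilon_a=(d(x)d_a(x))^{-1}\le r_0^{-2}$. In each $C^k$ norm, $v_{a,t}$ is $O(\epsilon_a)$. The contribution of guest $a$ to the denominator of $v_t$ is also $O(\epsilon_a)$. Hence $v_t-\sum_av_{a,t}=O(\sum_{a\ne b}\epsilon_a\epsilon_b)$.

The displacement of a small flow obeys the same $C^k$ bounds as its velocity. This gives the bound on $\psi$. The case of a single guest gives the bound on $\psi_a$.

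Let $T_t$ and $T_{a,t}$ be the flows, and let $e_t=(T_t-\mathrm{Id})-\sum_a(T_{a,t}-\mathrm{Id})$. Then
$$\dot e_t=\Big(v_t-\sum_av_{a,t}\Big)\circ T_t+\sum_a\big(v_{a,t}\circ T_t-v_{a,t}\circ T_{a,t}\big),$$
and $T_t-T_{a,t}=e_t+O(\sum_{b\ne a}\epsilon_b)$. Gronwall's lemma, on a slightly smaller disc, gives $e_1=O(\sum_{a\ne b}\epsilon_a\epsilon_b)$ in $C^{25}$. We scale back and use $\max(d_a,d_b)\ge\mathrm{sep}(w)/2$. ∎

We now fix $r_0$. By Lemma 4.1 with $\psi'=0$, we can take it so large that
$$\mathbb E_Ne^{8n|\mathcal E[\phi]|}\le2\qquad\text{whenever }|\phi|_S\le nM. \tag{4.2}$$
From now on, constants may depend on $r_0$.

## 5. Study of the guest charges

### 5.1. An exact formula

Define
$$W=\exp\Big(\mathcal E[\psi]+\beta\sum_i\mathsf f(Tx_i)\Big),\qquad\Gamma=e^{\beta\,\mathrm{Fluct}(U\circ T)},\qquad\Gamma_0=e^{\beta Q\,\mathrm{Fluct}(\mathsf l_\rho)}.$$
Let $W_a$ be the weight $W$ for the single guest $(q_a,w_a)$.

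**Proposition 5.1.** *We have $\mathcal Z_N(w)=b_N(w)\,\mathbb E_N[\Gamma W]$ and, for every $F\ge0$,*
$$\mathbb E_N^w[F(X)]=\frac{\mathbb E_N[F(TX)\,\Gamma W]}{\mathbb E_N[\Gamma W]}. \tag{5.1}$$
*The deterministic factor $b_N$ satisfies the bounds (2.1). For fixed $w$, it converges to a translation invariant function $b(w)$, which equals a constant $b_*>0$ when $\mathrm{sep}(w)\ge2r_0$.*

*Proof.* Since $\xi=\log|\cdot|*\nu$, completing the square gives
$$\mathsf F(X,\mu)-\mathrm{Fluct}(\xi)=\mathsf F(X,\mu-\nu)+\frac12\int\xi\,d\nu.$$
We change variables by $T$. We use (3.1), (4.1) and the identity $\mathrm{Fluct}(U)(TX)=\mathrm{Fluct}(U\circ T)(X)-\int U\,d\nu$. This gives
$$\mathbb E_N\big[Fe^{\beta\mathrm{Fluct}(u)}\big]=e^{D}\,\mathbb E_N[F(TX)\Gamma W],$$
where, with $I(\nu')=\iint\log|x-y|\,d\nu'd\nu'$,
$$D=\frac\beta2\big(I(\nu_1)-I(\nu_0)\big)-\beta\int\mathsf f\,d\mu-\int\Big[\big(\tfrac1\pi-\nu\big)\log(1-\pi\nu)+\nu\Big].$$
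The last term, with its sign, is $\int\log\det DT\,d\mu$; we used $\int\nu=0$.

We examine the terms of $D$.

- $I(\nu_1)-Q^2\log\sqrt N$ is bounded. For fixed $w$ it tends to a constant independent of $w$.
- $\frac12I(\nu_0)$ is a constant plus $\sum_{a<b}q_aq_b(\mathsf l_{r_0}*\omega_{r_0})(w_a-w_b)$. The function $\mathsf l_{r_0}*\omega_{r_0}$ is smooth and equals $\log|\cdot|$ outside $B(0,2r_0)$.
- $\int\mathsf f\,d\mu$ is a constant.
- The last integrand is $O(\nu^2)$, so its integral is bounded. As $N\to\infty$ the integral tends to the same expression with $\nu_0$ in place of $\nu$. That expression is translation invariant, and constant when $\mathrm{sep}(w)\ge2r_0$.

Inserting these facts into (1.2) proves the claims. ∎

**Lemma 5.2.** *The variables $\Gamma$, $\Gamma_0$ and $W$ are bounded in $L^{8n}(\mathbb P_N)$, and their logarithms are bounded in $L^1(\mathbb P_N)$. For fixed $w$, $\Gamma-\Gamma_0\to0$ in $L^2$. Finally, if $\mathrm{sep}(w)\ge10r_0$, then*
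$$\Big\|W-\prod_aW_a\Big\|_{L^2(\mathbb P_N)}\le C\,\mathrm{sep}(w)^{-\alpha}. \tag{5.2}$$

*Proof.* We have $|U\circ T-U|_S\le C/\rho$, so by (3.3) its fluctuation has $\|\cdot\|_{(1)}$ norm at most $C/\rho$. Up to an additive constant, $U(\sqrt N\,\cdot)$ is an element of $\mathcal X$ which depends only on $w/\sqrt N$, and continuously so. Lemma 3.2 then gives the statements on $\Gamma$ and $\Gamma_0$.

Next, $W\le e^{\mathcal E[\psi]}$, and $\mathbb E_N\sum_i|\mathsf f(Tx_i)|\le C$ by (3.2). Together with (4.2), this gives the bounds on $W$ and $\log W$.

Let $R=\mathrm{sep}(w)$. Lemmas 4.1–4.3 give $\|\mathcal E[\psi]-\sum_a\mathcal E[\psi_a]\|_{(1)}\le C/R$. By (4.2) and Hölder's inequality, the exponentials of these two quantities differ by at most $C/R$ in $L^2$.

The function $e^{\beta\mathsf f_a}$ takes values in $[0,1]$, is $\alpha$-Hölder, and equals $1$ outside $B(w_a,r_0)$. Also $|T-T_a|\le C/R$ in $B(w_a,2r_0)$. Hence
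$$\Big|\prod_{a,i}e^{\beta\mathsf f_a(Tx_i)}-\prod_{a,i}e^{\beta\mathsf f_a(T_ax_i)}\Big|\le CR^{-\alpha}\sum_a\#\big(X\cap B(w_a,2r_0)\big).$$
These particle numbers have bounded moments, and (5.2) follows. ∎

### 5.2. Proof of Theorem 1

By Lemma 5.2, the Cauchy–Schwarz and Jensen inequalities give $C^{-1}\le\mathbb E_N[\Gamma W]\le C$. This proves (2.1).

Let $\varphi=\varphi_K(\cdot-w_a)$ and $Y=\mathrm{Fluct}(\varphi)$. By (4.1),
$$Y(TX)=Y(X)+\mathrm{Fluct}(\varphi\circ T-\varphi)-\int\varphi\,d\nu.$$
Here $\int\varphi\,d\nu=q_a+O(16^K/N)=q_a+O(4^{-K})$. By (3.3), the middle term has $L^4$ norm at most $C/K$. The density in (5.1) is bounded in $L^2$. So (2.2) will follow from $\|Y\|_{L^4(\mathbb P_N)}\le CK^{-1/2}$.

Direct differentiation gives $\sum_i\nabla\varphi(x_i)\cdot\nabla_iH_N=2Y-\mathsf A[\nabla\varphi]$. Integrating by parts against $Y^3$, we get
$$2\beta\,\mathbb E_NY^4=3\,\mathbb E_N\Big[Y^2\sum_i|\nabla\varphi(x_i)|^2\Big]+\mathbb E_N\Big[Y^3\big(\beta\mathsf A[\nabla\varphi]+\mathrm{Fluct}(\Delta\varphi)\big)\Big].$$
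We have $|\nabla\varphi|_S\le C/K$ and $\int|\nabla\varphi|^2\le C/K$. By (3.3), the right-hand side is at most $CK^{-1}(\|Y\|_{L^4}^2+\|Y\|_{L^4}^3)$. The desired bound follows. ∎

## 6. The infinite-volume limit

Let $\mathbb Q_N=\Gamma_0\mathbb P_N/\mathbb E_N\Gamma_0$, viewed as a point process on $\mathbb C$. Its density with respect to $\mathbb P_N$ is bounded in $L^2$. By (3.2), the sequence $(\mathbb Q_N)$ is tight for the vague topology and its limit points are simple. From any subsequence we can thus extract one along which
$$\mathbb Q_N\Rightarrow P,\qquad\mathbb E_N\Gamma_0\to\gamma_0\in(0,\infty). \tag{6.1}$$
We work along it throughout this section.

A function is *local* if it depends only on the configuration in a bounded set. Let $\mathcal F_L$ be the $\sigma$-field generated by the configuration in $\{|x|>L\}$, and let $\mathcal T=\bigcap_L\mathcal F_L$.

### 6.1. Translation invariance given the tail

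**Proposition 6.1.** *The process $P$ is stationary. Every $\mathcal T$-measurable function is almost surely invariant under each translation.*

*Proof.* Fix $v\in\mathbb C$. Let $\phi_0$ be a smooth divergence-free field, equal to $v$ on $B(0,1)$ and supported in $B(0,2)$. For $K$ large, set
$$\phi=\frac1K\sum_{k=K+1}^{2K}\phi_0(2^{-k}\,\cdot).$$
We use Section 3.2 with a single point at the origin, so that $d=r_0+|x|$, and we take $N$ large in terms of $K$. Then $|\phi|\le C$, and $|D^j\phi|\le C_jK^{-1}d^{-j}$ for $j\ge1$.

**Step 1: the cost of the flow is small.** The flow $\Phi_t$ of $\phi$ preserves both Lebesgue measure and $\mu$. Let $H'$ and $H''$ be the first two derivatives of $H_N(\Phi_tX)$ at $t=0$. Since $\int e^{-\beta H_N(\Phi_tX)}dX$ does not depend on $t$,
$$\beta\,\mathbb E_N(H')^2=\mathbb E_NH''.$$
By (3.1),
$$H''=-\mathsf A[(\phi\cdot\nabla)\phi]+\tfrac12\mathcal Q\big[\mathrm{Re}([\phi]^2)\big].$$
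We have $|(\phi\cdot\nabla)\phi|_S\le C/K$, so by (3.3) the first term has expectation $O(1/K)$.

Arguing as for (3.4), we find that $[\phi]^2$ has weight
$$\frac C{K^2}\,\frac{\big(1+|\log(d(x)/d(y))|\big)^2}{(d(x)+d(y))^2}.$$
We apply the $L^1$ bound of Lemma 3.3. The first sum has $O(K)$ nonzero terms, each $O(K^{-2})$. The second sum is at most $CK^{-2}\sum_{0\le j\le k}(1+k-j)^24^{-k}\le CK^{-2}$. The third is $O(N^{-1}\log^3N)$. Hence $\mathbb E_N(H')^2\le C/K$ for $N$ large.

**Step 2: conclusion.** The density $\Gamma_0$ is invariant under $\Phi_t$, because $\mathsf l_\rho$ is constant on the support of $\phi$. So for bounded $h$,
$$\Big|\frac d{dt}\mathbb E_{\mathbb Q_N}h(\Phi_tX)\Big|=\beta\,\big|\mathbb E_{\mathbb Q_N}[h(\Phi_tX)H']\big|\le CK^{-1/2}\|h\|_\infty.$$

Take $h=FG$, where $F$ and $G$ are bounded, continuous and local, and $G$ is $\mathcal F_{2^{2K+1}}$-measurable. If $K$ is large in terms of $F$, then $h(\Phi_1X)=F(X+v)G(X)$. Letting $N\to\infty$, we obtain
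$$\big|\mathbb E_P[(F(X+v)-F(X))\,G]\big|\le CK^{-1/2}\|F\|_\infty\|G\|_\infty.$$
By approximation, this holds for every bounded $\mathcal F_{2^{2K+1}}$-measurable $G$.

If $G$ is $\mathcal T$-measurable we may let $K\to\infty$, and so the measure $G\,dP$ is translation invariant. The choice $G=1$ gives stationarity. The general case then gives $G(X+v)=G(X)$ almost surely. ∎

**Corollary 6.2.**

1. *If $F_1,\dots,F_n\in L^n(P)$, then as $\mathrm{sep}(w)\to\infty$,*
$$\mathbb E_P\prod_aF_a(X-w_a)\to\mathbb E_P\prod_a\mathbb E_P[F_a\mid\mathcal T].$$
2. *If $F_1,F_2\in L^2(P)$, there are a constant $c$ and $g\in L^1(\mathbb R^2)$ such that*
$$\mathbb E_P[F_1(X)F_2(X-x)]=c+\int e^{ik\cdot x}g(k)\,dk.$$

*Proof.* (1) By stationarity and Hölder's inequality, we may assume that the $F_a$ are bounded and local. Fix $L$. When $\mathrm{sep}(w)$ is large, all factors but the first depend only on the configuration outside $\bar B(w_1,L)$. We may therefore replace $F_1$ by $\mathbb E_P[F_1\mid\mathcal F_L]$.

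As $L\to\infty$, this converges in $L^1$ to $\mathbb E_P[F_1\mid\mathcal T]$. By stationarity the error is uniform in $w$, and by Proposition 6.1 the limit is translation invariant. The new factor is measurable outside every ball, so we can repeat the argument with $F_2,\dots,F_n$.

(2) We use a classical interpolation argument for stationary processes, see [Ro]. Let $F\in L^2(P)$ be local, with spectral measure $\sigma$. The map $e^{ik\cdot x}\mapsto F(X-x)$ extends to an isometry from $L^2(\sigma)$ into $L^2(P)$. Let $E\subset\mathbb R^2\setminus\{0\}$ be a Borel set of Lebesgue measure zero, and let $F_E$ be the image of $\mathbf 1_E$.

Suppose that $h\in L^2(\sigma)$ is orthogonal to $e^{ik\cdot x}$ for all $|x|\ge L$. Then the finite measure $h\sigma$ has a compactly supported Fourier transform, so it is absolutely continuous. In particular $h$ is orthogonal to $\mathbf 1_E$.

Thus $F_E$ lies in the closed span of $\{F(X-x):|x|\ge L\}$ for every $L$. It is therefore $\mathcal T$-measurable, hence invariant. Its spectral measure $\mathbf 1_E\sigma$ must then be carried by $\{0\}$, so $\sigma(E)=0$.

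Local functions are dense, so the spectral projection on $E$ vanishes on all of $L^2(P)$. Every cross-spectral measure is thus the sum of an atom at $0$ and an absolutely continuous measure. ∎

### 6.2. Convergence of the weights

**Lemma 6.3.** *For each $w$ there is an almost surely positive $W_w^\infty\in L^{4n}(P)$, with $W^\infty_{w+v}(X)=W^\infty_w(X-v)$, such that $\mathbb E_{\mathbb Q_N}W\to\mathbb E_PW_w^\infty$. If $V_a$ denotes this limit for the single charge $q_a$ at the origin, then also*
$$\mathbb E_{\mathbb Q_N}\prod_aW_a\to\mathbb E_P\prod_aV_a(X-w_a).$$

*Proof.* Fix $w$, let $L$ be large in terms of $w$, and let $N$ be large in terms of $L$. Define $\psi^L$ as in Section 4.2, with $L$ in place of $\rho$. Then $|\psi^L|_S\le M$ and $\psi^L=\psi$ on $\{d<L/4\}$. By Lemma 4.1,
$$\mathbb E_N|\mathcal E[\psi]-\mathcal E[\psi^L]|\le CL^{-1/5}.$$

Next, multiply the kernel in $\mathcal E[\psi^L]$ by $\eta((x-w_1)/L^2)\,\eta((y-w_1)/L^2)$. The discarded kernel has weight $C/(d(x)d(y))$. On its support, one variable has $d\le2L$ and the other has $d\ge L^2/2$. By Lemma 3.3, its contribution is at most $C(L^{-2}+N^{-1/2})$ in $L^1$.

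With these two changes, $W$ becomes a local function $W_w^L$ which does not depend on $N$. It is covariant under translations and continuous at every simple configuration. Moreover, $W-W_w^L\to0$ in $\mathbb Q_N$-probability as $N\to\infty$ and then $L\to\infty$.

It follows that $(W_w^L)_L$ is Cauchy in $P$-probability, with some limit $W_w^\infty$, and that $W$ converges in law to $W^\infty_w$. The same reasoning applies to $\prod_aW_a$. The bounds of Lemma 5.2 give uniform integrability. By Fatou's lemma, they also give $W_w^\infty\in L^{4n}(P)$ and $W_w^\infty>0$ almost surely. For the last point, note that $\log W$ is tight under $\mathbb P_N$, hence under $\mathbb Q_N$. ∎

### 6.3. Proof of Theorem 2 and Corollary 2.1

Along a subsequence satisfying (6.1), Proposition 5.1 and Lemmas 5.2 and 6.3 give, for every $w$,
$$\mathcal Z_N(w)\to\mathcal Z(w)=\gamma_0\,b(w)\,\mathbb E_PW_w^\infty.$$
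After a further extraction, every subsequential limit has this form. It is translation invariant because $P$ is stationary. It is rotation invariant because $\mathcal Z_N$ is. By (5.2),
$$\mathcal Z(w)=\gamma_0b_*\,\mathbb E_P\prod_aV_a(X-w_a)+O\big(\mathrm{sep}(w)^{-\alpha}\big). \tag{6.2}$$
Corollary 6.2(1) now gives (2.3), with
$$\mathcal Z_\infty=\gamma_0b_*\,\mathbb E_P\prod_a\mathbb E_P[V_a\mid\mathcal T]\in(0,\infty).$$

For $n=2$, we apply Corollary 6.2(2) to (6.2) and average over the direction of $w_2-w_1$. This gives (2.4), where the constant is identified by letting $r\to\infty$. Theorem 2 is proved. ∎

For Corollary 2.1, take $\beta=2m$ and $q_1=q_2=\frac12$. Then
$$\tilde\rho_N(x,y)=c_N'\,|x-y|^{-m/2}\,\mathcal Z_{N-1}(x,y).$$
By (2.1), used with a slightly larger $\lambda$, and by continuity at $x=y$, this is comparable to $c_N'(1+|x-y|)^{-m/2}$. The diagonal $\tilde\rho_N(x,x)$ is the one-point density. By Proposition 3.1, its average over a large fixed disc is bounded above and below. Hence so is $c_N'$, and the last claim follows from (2.3). ∎

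## 7. Proof of the fractional statistics

In this section $\beta=2m$ and $q_a=1/m$, so that $\alpha=1$. By (1.4), we must show that $\mathrm{Im}\,\partial\log\mathcal Z_N$ is negligible. We will use that, for a radial function $f(r)$ of $z=re^{i\vartheta}$,
$$\mathrm{Im}\,\partial f=\tfrac12\,rf'(r)\,d\vartheta. \tag{7.1}$$

### 7.1. Bounds on derivatives

**Lemma 7.1.** *The derivatives of $\mathcal Z_N$ of any fixed order are bounded on $\{\mathrm{sep}(w)\ge10,\ |w_a|\le\lambda\sqrt N-1\}$, uniformly in $N$.*

*Proof.* For $w$ and $w'$ within distance $1$ of a point of this set, consider
$$c_N^{-1}\langle\Psi_{w'},\Psi_w\rangle\,e^{-\sum_aw_a\bar w_a'}\prod_{a<b}\big((w_a-w_b)(\bar w_a'-\bar w_b')\big)^{1/m}.$$
This function is holomorphic in $(w,\bar w')$. By (1.3), it equals $\mathcal Z_N(w)$ when $w'=w$. By the Cauchy–Schwarz inequality, its modulus is at most $(\mathcal Z_N(w)\mathcal Z_N(w'))^{1/2}e^{|w-w'|^2/2}\le C$. Cauchy's estimates conclude the proof. ∎

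Thus, on $\{\mathrm{sep}(w)>10\}$, we have $\log\mathcal Z_N\to\log\mathcal Z$ in $C^1_{\rm loc}$, and $\mathcal Z$ has bounded derivatives. For $n=2$, $\mathcal Z(r)$ converges and $\mathcal Z''$ is bounded, so
$$\mathcal Z'(r)\to0\qquad\text{as }r\to\infty. \tag{7.2}$$

### 7.2. Estimating the error along a braid

Let $\gamma$ be admissible, and write $w_1-w_2=re^{i\vartheta}$ along it. Let $I\subset(0,\infty)$ be a compact interval containing the range of $r$. For a function $f$ on $I$ with modulus of continuity $\varpi_f$, set
$$\|f\|_*=\sup_I|f|+\int_0^1\varpi_f(h)\,h^{-3/2}\,dh.$$

**Lemma 7.2.** *For $f\in C^1(I)$, we have $\big|\int_\gamma rf'(r)\,d\vartheta\big|\le C_\gamma\|f\|_*$.*

*Proof.* Pieces on which $w_1-w_2$ is constant do not contribute. We cut the other pieces into finitely many short closed intervals. On each of them, $r$ has either no critical point, or exactly one, located at an endpoint.

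In the first case the integral is $\int(r\dot\vartheta/\dot r)\,d(f\circ r)$. Integration by parts bounds it by $C\sup_I|f|$.

In the second case we use a smooth parameter $t\in[0,t_0]$, with $t_0\le1$, such that $r=r_c\pm t^2$. The integral becomes
$$\int_0^{t_0}\frac{p(t)}t\,d\big[f(r_c\pm t^2)-f(r_c)\big],$$
with $p$ smooth. We integrate by parts. The boundary term at $0$ vanishes because $f$ is $C^1$. The result is at most $C\sup_I|f|+C\int_0^{t_0}\varpi_f(t^2)t^{-2}dt\le C\|f\|_*$. ∎

**Lemma 7.3.** *We have $\|\mathcal Z(R\,\cdot)-\mathcal Z_\infty\|_*\to0$ as $R\to\infty$.*

*Proof.* We use the identity
$$\int_0^\infty\min(Ah,B)\,h^{-3/2}dh=4\sqrt{AB}. \tag{7.3}$$
Recall that $|J_0(x)|+|J_0'(x)|\le C(1+x)^{-1/2}$. For any $\kappa>0$, the modulus of continuity of $J_0(\kappa\,\cdot)$ on $I$ is therefore at most $C(1+\kappa)^{-1/2}\min(\kappa h,1)$. By (7.3), $\|J_0(\kappa\,\cdot)\|_*\le C$ uniformly in $\kappa$.

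Let $G_R(r)=\int_0^\infty J_0(kRr)s(k)\,dk$. We obtain $\|G_R\|_*\le C\|s\|_{L^1}$. If $s\in C_c^\infty(0,\infty)$, then $G_1$ is a radial Schwartz function on $\mathbb R^2$, and so $\|G_R\|_*\to0$. By density, $\|G_R\|_*\to0$ for every $s\in L^1$.

Now let $f_R=\mathcal Z(R\,\cdot)-\mathcal Z_\infty$ and $\delta_R=\sup_{r\in I}|\mathcal Z'(Rr)|$. By (2.4) with $\alpha=1$,
$$\varpi_{f_R}(h)\le\min\Big(R\delta_Rh,\ \varpi_{G_R}(h)+\frac CR\Big)\le\varpi_{G_R}(h)+\min\Big(R\delta_Rh,\frac CR\Big).$$
By (7.3), $\|f_R\|_*\le\|G_R\|_*+C/R+C\sqrt{\delta_R}$. This tends to $0$ by (7.2). ∎

### 7.3. Conclusion: proof of Theorem 3

(1) Let $g_R=\log(\mathcal Z(R\,\cdot)/\mathcal Z_\infty)$. The logarithm is Lipschitz near $1$, so Lemma 7.3 gives $\|g_R\|_*\to0$. The function $\mathcal Z$ depends only on $|w_1-w_2|$. So for $R$ large, (1.4), (7.1) and Lemma 7.1 give
$$\lim_{N\to\infty}\Theta_N(R\gamma)=\frac{k\pi}m-\frac12\int_\gamma rg_R'(r)\,d\vartheta.$$
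The integral tends to $0$ by Lemma 7.2.

(2) By (2.3), $\log\mathcal Z(Rw)$ converges to a constant, locally uniformly away from the diagonals. Its derivatives therefore tend to $0$ as distributions.

(3) By rotation invariance, $\log\mathcal Z_N(zx,-zx)=f(|z|)$ for some function $f$. By (2.1), $|f|\le C$ on $[1,\Lambda]$. Along the two spirals, $d\vartheta=\pm\frac\pi{2\log\Lambda}\frac{dr}r$. The map $z\mapsto(zx,-zx)$ is holomorphic, so (1.4) and (7.1) give
$$\Theta_N(\gamma)=\frac\pi m-\frac\pi{2\log\Lambda}\big(f(\Lambda)-f(1)\big).$$
This completes the proof. ∎
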